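\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\bB}{\mathbf B}
\newcommand{\bb}{\mathbf b}
\newcommand{\be}{\mathbf e}
\newcommand{\mm}{\mu_{\min}}
\newcommand{\Vc}{\check V}
\newcommand{\les}{\lesssim}
\DeclareMathOperator{\dv}{div}
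\DeclareMathOperator{\tr}{tr}

\title{Shock formation and sharp lifespan for 2D and 3D hyperbolic systems with general small data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study quasilinear symmetric hyperbolic systems in two and three space dimensions with small, smooth, compactly supported data. Suppose that in some direction the fastest characteristic speed is simple and genuinely nonlinear, and that its front has nonzero curvature. We prove that a shock forms whenever the corresponding radiation field is nonzero, at the time predicted by the Burgers equation. No symmetry, polarization or nondegeneracy condition is imposed on the data. It follows that John's lower bound for the lifespan of 3D elastic waves and H\"ormander's lower bound for 2D quasilinear wave equations are sharp. It also follows that every non-static profile, taken with small amplitude, produces a shock for the full compressible Euler equations and for 3D ideal magnetohydrodynamics. This establishes for these systems the inevitable shock formation conjectured by Klainerman, Wang, Yang and Yu.
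\end{abstract}

\noindent{\bf Keywords:} Symmetric hyperbolic system, shock formation, lifespan, radiation field, elastic wave, good unknown

\medskip
\noindent{\bf Mathematical Subject Classification:} 35L60, 35L67, 35L72, 74J30, 76N10

\tableofcontents

\section{Introduction}

Let $d=2$ or $3$. We consider the Cauchy problem
\begin{equation}\label{sys}
A^0(U)\p_tU+\sum_{j=1}^dA^j(U)\p_jU=0,\qquad U|_{t=0}=\ve U_0,
\end{equation}
where $U\in\R^m$, the matrices $A^0,\dots,A^d$ are symmetric and smooth near $U=0$, and $A^0>0$. The profile $U_0\in C_0^\infty(\R^d)$ is supported in $\{|x|\le R\}$, and $\ve>0$ is small. The lifespan of the smooth solution is denoted by $T_\ve$.

In one dimension, John \cite{J74} proved that small compactly supported solutions of genuinely nonlinear strictly hyperbolic systems blow up. Klainerman, Wang, Yang and Yu \cite{KWYY} recently obtained the analogous statement for 3D irrotational isentropic gas flow: every nontrivial profile produces a shock, at the time given by its radiation field. In \cite[Section 1.1]{KWYY} they conjecture that shocks are equally inevitable for other equations of continuum mechanics in dimensions two and three. They make the same conjecture for the Euler system with vorticity and entropy, where they report work in progress. We address these questions through the general system \eqref{sys}.

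Let $\lambda(U,\xi)$ be the largest eigenvalue of $A^0(U)^{-1}\sum_j\xi_jA^j(U)$, and let $\lambda_0(\xi)=\lambda(0,\xi)$. The function $\lambda_0$ is convex and homogeneous of degree one. Smooth solutions of \eqref{sys} vanish in the \emph{undisturbed region}
\begin{equation}\label{quiet}
\bigcup_{|\xi|=1}\{(t,x):x\cdot\xi\ge \lambda_0(\xi)t+R\}.
\end{equation}
We call $\xi\in\mathbb S^{d-1}$ \emph{regular} if $\lambda_0(\xi)$ is a simple eigenvalue and
$\kappa(\xi):=\det\big(\nabla^2\lambda_0(\xi)|_{\xi^\perp}\big)>0$.
For such $\xi$, take left and right eigenvectors $\ell(\xi),r(\xi)$ at $U=0$ with $\ell\cdot r=1$, and set
\[
\Gamma(\xi)=\nabla_U\lambda(0,\xi)\cdot r(\xi),\qquad n=\frac{d-1}2,\qquad
\Theta(t)=\begin{cases}2\sqrt t,&d=2,\\ \log t,&d=3.\end{cases}
\]
With the Radon transform $\cR[f](s,\xi)=\int_{x\cdot\xi=s}f$, the analogue of Friedlander's radiation field \cite{Fr} is
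\begin{equation}\label{F}
F(s,\xi)=(2\pi)^{-n}\kappa(\xi)^{-1/2}(-\p_s)^n\cR[\ell(\xi)\cdot U_0](s,\xi),
\end{equation}
where $(-\p_s)^{1/2}f(s)=-\pi^{-1/2}\int_0^\infty f'(s+z)z^{-1/2}dz$. Define
\[
H=\sup\{-\Gamma(\xi)\p_sF(s,\xi):\ s\in\R,\ \xi\text{ regular}\}.
\]
The function $F(\cdot,\xi)$ tends to zero at $\pm\infty$, and by Abel inversion it vanishes identically only if $\cR[\ell\cdot U_0](\cdot,\xi)$ does. Hence, if
\begin{equation}\label{nonzero}
\Gamma(\xi_0)\,\cR[\ell(\xi_0)\cdot U_0](\cdot,\xi_0)\not\equiv0\quad\text{for some regular }\xi_0,
\end{equation}
then there is $s_0<R$ with
\begin{equation}\label{point}
H_0:=-\Gamma(\xi_0)\p_sF(s_0,\xi_0)>0.
\end{equation}

\begin{definition}\label{def}
The solution \emph{forms a shock at time $T^*$} if there are $t_0<\min(T_\ve,T^*)$, a tube $\cD=\bigcup_{t_0\le t<T^*}\{t\}\times\cD_t$ with compact sections, and a smooth solution $U$ on $\cD$ with the following properties.
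\begin{itemize}
\item[(i)] At $t=t_0$, $U$ equals the solution of \eqref{sys}. The lateral boundary of $\cD$ consists of a front part and a rear part. The front part lies in \eqref{quiet}, and $U=0$ near it. On the rear part $\sum_{j=0}^d\mathbf n_jA^j(U)\ge0$, where $\mathbf n$ is the outer normal.
\item[(ii)] $|U|\les\ve t^{-n}$, while $\|\nabla U(t)\|_{L^\infty(\cD_t)}\sim(T^*-t)^{-1}$ for $t$ near $T^*$.
\item[(iii)] In suitable coordinates $(t,\sigma,y)$ on $\cD$, both $x$ and $U$ are $C^7$ up to $t=T^*$, and $\det\frac{\p x}{\p(\sigma,y)}$ has a zero at $t=T^*$.
\end{itemize}
\end{definition}

By (i) and the $L^2$ estimate for the difference of two solutions, $U$ agrees on $\cD$ with the solution of \eqref{sys} as long as the latter exists. Thus $T_\ve\le T^*$. Our first result is the following.

\begin{theorem}\label{T1}
Assume \eqref{nonzero}, and let $(s_0,\xi_0)$ satisfy \eqref{point}. There is a finite $H_*\in[H_0,H]$ such that, for small $\ve>0$, the solution of \eqref{sys} forms a shock at a time $T^*_\ve$ with
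\begin{equation}\label{limit}
\lim_{\ve\to0}\ve\,\Theta(T_\ve^*)=\frac1{H_*}.
\end{equation}
In particular $\limsup_{\ve\to0}\ve\Theta(T_\ve)\le 1/H$, and one can take $H_*=H$ when the supremum is attained.
\end{theorem}

We apply this to four problems, always with profiles in $C_0^\infty$. The first is 3D isotropic hyperelasticity,
\begin{equation}\label{el}
\p_t^2\phi=\dv W'(\nabla\phi),\qquad(\phi,\p_t\phi)|_{t=0}=\ve(f_0,f_1),\qquad\phi\in\R^3.
\end{equation}
Here $W$ is smooth, $W(O\mathsf pO^T)=W(\mathsf p)$ for rotations $O$, and the linearized right hand side is $c_2^2\Delta\phi+(c_1^2-c_2^2)\nabla\dv\phi$ with $c_1>c_2>0$. Two material constants will appear:
\[
k_1=\frac{d^3}{dz^3}W(z\,e_1\otimes e_1)\Big|_{z=0},\qquad
k_2=\int_{\mathbb S^2}\frac{W'''(0)(\xi\otimes\xi,\,e_2\otimes e_1,\,e_2\otimes e_1)}{c_1-c_2\xi_1}\,d\xi .
\]
The next two are ideal magnetohydrodynamics (MHD) and its special case $\bB\equiv0$, the full Euler system:
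\begin{equation}\label{mhd}
\left\{\begin{aligned}
&(\rho c^2)^{-1}\dot p+\dv v=0,\qquad \rho\dot v+\nabla\big(p+\tfrac12|\bB|^2\big)-\bB\cdot\nabla\bB=0,\\
&\dot\bB-\bB\cdot\nabla v+\bB\dv v=0,\qquad \dot S=0,\\
&(p,v,\bB,S)|_{t=0}=(\bar p,0,\bb,\bar S)+\ve(p_1,v_1,\bB_1,S_1),\qquad\dv\bB_1=0.
\end{aligned}\right.
\end{equation}
The dot means $\p_t+v\cdot\nabla$, and $p=p(\rho,S)$ is smooth. At the background state we assume $\rho=1$, $c^2=p_\rho>0$ and $2p_\rho+p_{\rho\rho}>0$, as for polytropic gases. The last problem is
\begin{equation}\label{wave}
\sum_{i,j=0}^2g^{ij}(\p\phi)\p^2_{ij}\phi=0,\qquad(\phi,\p_t\phi)|_{t=0}=\ve(f_0,f_1),\qquad x\in\R^2,
\end{equation}
with $g$ smooth and symmetric, $g^{00}=-1$ and $g(0)=\operatorname{diag}(-1,1,1)$.

We say that a shock has \emph{order} $k$ if $\ve^k\Theta(T^*_\ve)$ has a finite positive limit as $\ve\to0$.

\begin{theorem}\label{T2}
For each fixed profile and small $\ve>0$, the following hold.

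(A) Consider \eqref{el} with $k_1\ne0$. If $(\dv f_0,\dv f_1)\not\equiv0$, then a shock forms, and
\begin{equation}\label{elH}
\lim_{\ve\to0}\ve\log T_\ve=\lim_{\ve\to0}\ve\log T^*_\ve=\frac1H,\qquad
H=\max_{s,\xi}\frac{k_1}{8\pi c_1^3}\,\p_s^2\big(c_1\p_s\cR[\xi\cdot f_0]-\cR[\xi\cdot f_1]\big).
\end{equation}
If $(f_0,f_1)\not\equiv0$ is divergence free and $k_2\neq0$, then a shock of order $2$ forms.

(B) For the full Euler system with $d=2,3$, a shock forms whenever $(p_1,v_1)\not\equiv0$. If $(p_1,\dv v_1)\not\equiv0$, then $\ve\Theta(T^*_\ve)\to1/H$. Otherwise a shock of order $2$ forms.

(C) For \eqref{mhd} with $d=3$ and $\bb\ne0$, a shock forms whenever $(p_1,v_1,\bB_1)\not\equiv0$. There is one of order $1$ if $(p_1,\dv v_1,\bb\cdot v_1,\bb\cdot\bB_1)\not\equiv0$, and one of order $2$ otherwise.

(D) If \eqref{wave} violates the first null condition and $(f_0,f_1)\not\equiv0$, then a shock forms, and
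\[
\lim_{\ve\to0}\ve\sqrt{T_\ve}=\lim_{\ve\to0}\ve\sqrt{T^*_\ve}=\frac1{2H}.
\]
\end{theorem}

\begin{remark}\label{lower}
The lower bound
\begin{equation}\label{lb}
\liminf_{\ve\to0}\ve\Theta(T_\ve)\ge1/H
\end{equation}
is due to H\"ormander \cite[Section 6.5]{Ho} for \eqref{wave}, and to John \cite{J88} for \eqref{el} (see also \cite{Ku}). Those works express $H$ through the radiation field of $\phi$, or of its longitudinal part, whose $s$-derivative is our $F$. We use \eqref{lb} only to obtain the limits for $T_\ve$ in (A) and (D).
\end{remark}

\begin{remark}
For \eqref{el}, small solutions are global when $k_1=0$, by Agemi \cite{Ag} and Sideris \cite{Si00}. When $k_1\neq0$, John \cite{J84} proved blowup for radial data. Shock formation for plane symmetric elastic and MHD waves is analyzed in \cite{ACY1,ACY2}. To our knowledge, neither system had been treated for general small data. The equation $k_2=0$ is one nontrivial affine condition on the third order elastic constants.
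\end{remark}

\begin{remark}
Alinhac \cite{Al1,Al2} proved the blowup in (D) under a nondegeneracy assumption at the point where $H$ is attained. Part (D) removes that assumption, and it covers the steady supersonic potential equation of \cite{DXY} with small data. For scalar equations in 3D we refer to \cite{Ch,CM,Sp,KWYY}. Those proofs rest on the Lorentzian geometry of a wave operator, which \eqref{sys} does not have in general.
\end{remark}

\begin{remark}
Sideris \cite{Si85} proved breakdown for the 3D Euler equations under sign conditions. Shocks with vorticity or entropy were constructed from specially prepared data in \cite{LS1,LS2,BSV}, and Speck \cite{Sp1,Sp2} treated certain systems with several speeds near plane symmetry. The only profiles excluded in (B) and (C) give static solutions, so these hypotheses cannot be weakened.
\end{remark}

\begin{remark}
The threshold for $\ve$ depends on the profile. As in \cite{KWYY}, the shock lies in the part of the development next to the outermost front, and an earlier singularity elsewhere is not excluded. In particular, (B) and (C) give only upper bounds for $T_\ve$. For the shocks of order $2$, the 3D bound is $\exp(C/\ve^2)$, rather than the bound $\exp(C/\ve)$ of \cite{KWYY}. Divergence free elastic data with $k_2=0$ are not treated.
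\end{remark}

We now describe the proof of Theorem \ref{T1}. Its first step parallels the observation of Ding, Xin and Yin \cite{DXY} that compatibility conditions on a pulse need not be assumed, because the evolution creates them. They integrate the equation across the pulse from the undisturbed side, obtain improved estimates at a later time, and begin the geometric argument there. Compact support then supplies a compressive point for every nontrivial profile.

For \eqref{sys}, the compatibility condition is that $U$ be polarized along $r(\xi)$. In Proposition \ref{lin}, a similar integration shows that near the fastest front the other components are smaller by a factor $1/t$. This needs no information about the slower speeds, which may cross or fail to disperse. Two further points allow us to follow the pulse up to the shock.

\medskip
\noindent\textbf{$\bullet$ An explicit unfolding}

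\smallskip
Let $s$ be the distance to the linear front along a fixed axis, $u$ the normalized amplitude, $\tau=\ve\Theta(t)$, and $\beta$ the Burgers coefficient. Instead of solving an eikonal equation, we use the coordinate $\sigma=s-\tau\beta u$ of the implicit solution of the Burgers equation. Then $\mu=\p s/\p\sigma$ plays the role of Christodoulou's inverse foliation density \cite{Ch}. The description of the singularity by a degenerate change of variables is that of Alinhac \cite{Al1,Al2}.

\medskip
\noindent\textbf{$\bullet$ A good unknown with small commutators}

\smallskip
The loss of derivatives caused by the unfolding is removed by the good unknown of Alinhac \cite{Al0}. A weight $e^\sigma$, similar to the ghost weight of \cite{Al3}, gives a spacetime term of size $t$ for the unpolarized components. Every commutator that is singular as $\mu\to0$ contains one of these components or a factor $1/t$. Consequently the energy stays below $C\mm^{-2}$ over the whole time interval, which is exponentially long in 3D. As in \cite{Ch}, this degeneracy disappears at lower orders.

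\medskip
Section \ref{S2} contains the linear asymptotics and the good unknown. Section \ref{S3} states the bootstrap assumptions, and Section \ref{S4} studies $\mu$. The energy estimates are carried out in Sections \ref{S5} and \ref{S6}, where Theorem \ref{T1} is proved. Theorem \ref{T2} is proved in Section \ref{S7}.

\medskip
\noindent\textbf{Notations.} The index $a$ runs over $2,\dots,d$, the index $\alpha$ over $0,2,\dots,d$, and repeated indices are summed. We write
\[
h=1/t,\qquad \nu=\ve t^{1-n},\qquad\tau=\ve\Theta(t),\qquad D=t\p_t,
\]
so that $Dh=-h$, $D\tau=\nu$ and $D\nu=(1-n)\nu$. The first basis vector of $\R^m$ is $\be$, and $\Pi$ is the orthogonal projection onto $\be^\perp$. The fields $Z$ are $Z_0=D$, $Z_a=\p_{y_a}$ and $\p_s$. From Subsection \ref{S23} on, they are taken in the coordinates $(t,\sigma,y)$, with $\p_\sigma$ in place of $\p_s$. Finally, $|Z^{\le j}f|=\max_{|I|\le j}|Z^If|$. Implicit constants are independent of $\ve$ and of the starting time $t_0$.

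\section{Preliminaries}\label{S2}

We rotate so that $\xi_0=e_1$. For use in Section \ref{S7} we allow data $\ve U_0^\ve$, where $U_0^\ve$ is supported in $\{|x|\le R\}$ and tends to $U_0$ in $C^\infty$. We use the standard local theory of symmetric hyperbolic systems \cite[Chapter 2]{Ma}. In particular, for each fixed $t'$ the solution exists on $[0,t']$ for small $\ve$, and
\begin{equation}\label{conv}
\ve^{-1}U\to U^{(1)}\quad\text{in }C^\infty([0,t']\times\R^d),
\end{equation}
where $U^{(1)}$ solves the system linearized at $0$ with data $U_0$.

\subsection{The system near the fastest front}

Let $\zeta=(1,\zeta')$. Since $e_1$ is regular, $\zeta'\mapsto y=\nabla_{\zeta'}\lambda_0(\zeta)$ is a diffeomorphism from a neighborhood of $0$ onto a ball centered at some $y_0$. We regard $\zeta$ and $\xi=\zeta/|\zeta|$ as functions of $y$, and shrink the ball so that $\xi$ is regular and $|\zeta|\le2$. The function $q(y)=\lambda_0(\zeta)-\zeta'\cdot y=\p_1\lambda_0(\zeta)$ satisfies $\nabla q=-\zeta'$. Introduce the coordinates
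\begin{equation}\label{sy}
y_a=x_a/t,\qquad s=x_1-tq(y),\qquad\text{that is,}\qquad x=t\nabla\lambda_0(\xi)+se_1 .
\end{equation}
Then $\nabla_xs=\zeta$, $\p_ts=-\lambda_0(\zeta)$ and $x\cdot\zeta=\lambda_0(\zeta)t+s$. Hence $\{s\ge2R\}$ lies in the undisturbed region.

Normalize $r\cdot A^0(0)r=1$, so that $\ell=A^0(0)r$. This does not change $\Gamma F$. The matrix $\sum_j\zeta_jA^j(0)-\lambda_0(\zeta)A^0(0)$ is negative semidefinite with kernel $\R r$. Thus there is a smooth invertible matrix $P(y)$, with first column $r(\xi)$, which reduces it by congruence to $-\Pi$. Put
\[
U=\ve t^{-n}P(y)V=h\nu P(y)V,\qquad V=(u,w)\in\R\times\R^{m-1}.
\]
The system becomes
\begin{equation}\label{Veq}
B^\alpha Z_\alpha V+GV+tM\p_sV=0,
\end{equation}
where the coefficients are the following smooth functions of $(y,h\nu V)$:
\begin{align*}
B^0&=P^TA^0P,& B^a&=P^T(A^a-y_aA^0)P,\\
G&=-nB^0+P^T(A^a-y_aA^0)\p_{y_a}P,& M&=P^T\Big(\sum_j\zeta_jA^j-\lambda_0(\zeta)A^0\Big)P .
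\end{align*}
We write $dM$ for the differential of $M$ in its second argument, and set $\beta(y)=|\zeta|\Gamma(\xi)$.

\begin{lemma}\label{struct}
At $(y,0)$ one has $M=-\Pi$, $B^0_{11}=1$, $B^a_{11}=G_{11}=0$ and $dM_{11}\cdot\be=\beta$.
\end{lemma}

\begin{proof}
The first two identities hold by construction. The symmetric matrix $\mathcal A=\sum_j\zeta_jA^j(U)-\lambda(U,\zeta)A^0(U)$ has a smooth null vector, so $r\cdot(d\mathcal A)r=0$ at $U=0$. The derivative in $U$ along $r$ gives the last identity. The derivative in $\zeta_a$ gives $r\cdot(A^a-y_aA^0)r=0$, which is $B^a_{11}=0$. Differentiating this relation in $y_a$ and summing, we get $2r\cdot(A^a-y_aA^0)\p_{y_a}r=d-1$. This is $G_{11}=0$.
\end{proof}

For $1\le t\le\infty$ define
\[
\sigma_-(t,y)=s_0-1+K|y-y_0|^2-t^{-1/2},\qquad\Omega_t=\{(s,y):\sigma_-(t,y)\le s\le2R+1\}.
\]
Here $K$ is any fixed number so large that $\Omega_1$ lies inside the coordinate chart. The sets $\Omega_t$ are convex and decrease to $\Omega_\infty$, so Sobolev inequalities hold on them uniformly.

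\subsection{Polarization of the linear solution}

\begin{proposition}\label{lin}
Write $U^{(1)}=t^{-n}PV^{(1)}$ and $V^{(1)}=(u^{(1)},w^{(1)})$. For large $t$ and every $I$,
\begin{equation}\label{linb}
|Z^IV^{(1)}|\le C_I,\qquad|Z^Iw^{(1)}|+|DZ^Iu^{(1)}|\le C_Ih\qquad\text{on }\Omega_t .
\end{equation}
On $\Omega_\infty$, $u^{(1)}$ converges with all derivatives, at the rate $O(h)$, to $u_\infty(s,y)=F(s/|\zeta|,\xi)$.
\end{proposition}

\begin{proof}
We drop the superscripts. The function $V$ solves \eqref{Veq} with coefficients evaluated at $(y,0)$. The last $m-1$ rows read
\begin{equation}\label{linw}
\p_s\Pi V=h\,\Pi(B^\alpha Z_\alpha V+GV).
\end{equation}
Fix $k$. For $|I|\le k$, the function $V^I=Z^IV$ solves the same linear system with a source $f^I$. The commutators with $t\Pi\p_s$ have zero first component, and \eqref{linw} bounds them by $|Z^{\le k}V|$. The $(1,1)$ entries of $B^\alpha$ and $G$ are constant. Hence
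\[
|f^I|\les|Z^{\le k}V|,\qquad |\be\cdot f^I|\les|Z^{\le k}w|.
\]
Multiplying by $2e^sV^I$ and using Lemma \ref{struct}, we obtain
\[
Z_\alpha(e^sB^\alpha V^I\cdot V^I)-t\p_s(e^s|\Pi V^I|^2)+te^s|\Pi V^I|^2\le C|Z^{\le k}V|\,|Z^{\le k}w|.
\]
Integrate over $\Omega_t$. The boundary $s=\sigma_-$ contributes the quadratic form of $-t\Pi-B^\alpha Z_\alpha\sigma_-$ to the derivative of the energy. On a vector $z$, this form is at most
\[
-t|\Pi z|^2+C|z||\Pi z|-ct^{-1/2}|z|^2,
\]
which is nonpositive for large $t$. Let $E_k=\sum_{|I|\le k}\int_{\Omega_t}e^sB^0V^I\cdot V^I$. After summing in $I$ and applying Cauchy's inequality, we get $DE_k\les hE_k$. So $E_k$ is bounded, which gives the first estimate in \eqref{linb}. Integrating the derivatives of \eqref{linw} from $s=2R$, where $V$ vanishes, gives the estimate for $w$. The first row of \eqref{Veq} then gives the estimate for $Du$. Thus the limit $u_\infty$ exists.

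To identify it, fix an interior point $(s_1,y)$ of $\Omega_\infty$, and let $\xi=\xi(y)$ and $z=s_1/|\zeta|$. Since $\ell$ is a left eigenvector,
\begin{equation}\label{radon}
\cR[\ell\cdot U_0](z,\xi)=\cR[\ell\cdot U^{(1)}(t)](z+\lambda_0(\xi)t,\xi).
\end{equation}
Parametrize the hyperplane on the right by $x=t\nabla\lambda_0(\xi)+\sqrt t\,\eta+z\xi$ with $\eta\in\xi^\perp$. Its area element is $t^nd\eta$. Applying \eqref{quiet} in the direction of $\xi+t^{-1/2}\eta/|\eta|$ shows that $|\eta|\le C$ on the support of $U^{(1)}$.

Write the same point as $x=t\nabla\lambda_0(\xi+\delta)+se_1$, as in \eqref{sy}, so that $\delta=O(t^{-1/2})$. Let $\Lambda=\nabla^2\lambda_0(\xi)$. Taking the scalar product with $\xi$ and using Taylor's formula gives
\[
s/|\zeta|=z+\tfrac t2\Lambda\delta\cdot\delta+o(1).
\]
Thus $s$ is bounded, and $\sqrt t\,\Lambda\delta=\eta+o(1)$. It follows that $s/|\zeta|\to z+\frac12\Lambda^{-1}\eta\cdot\eta$, with the inverse taken on $\xi^\perp$. Set $\tilde F(z)=u_\infty(|\zeta|z,y)$, extended by zero for large $z$. Dominated convergence in \eqref{radon} gives
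\[
\cR[\ell\cdot U_0](z,\xi)=\kappa^{1/2}\int_{\R^{d-1}}\tilde F\big(z+\tfrac12|\eta|^2\big)d\eta .
\]
The integral equals $2\pi\int_z^\infty\tilde F$ if $d=3$, and $\sqrt2\int_0^\infty\tilde F(z+z')z'^{-1/2}dz'$ if $d=2$. Differentiation in the first case and Abel inversion in the second give $\tilde F=F(\cdot,\xi)$.
\end{proof}

Since $\beta\p_su_\infty=\Gamma(\xi)(\p_sF)(s/|\zeta|,\xi)$ and $(s_0,y_0)\in\Omega_\infty$, the number
\[
H_*:=\max_{\Omega_\infty}(-\beta\p_su_\infty)
\]
belongs to $[H_0,H]$.

\subsection{The unfolding and the good unknown}\label{S23}

Replace $s$ by the coordinate $\sigma$ defined through
\begin{equation}\label{phi}
s=\varphi(t,\sigma,y):=\sigma+\tau\beta u,\qquad\mu:=\p_\sigma\varphi=1+\tau\beta u_\sigma .
\end{equation}
As long as $\mu>0$, equation \eqref{Veq} is equivalent to
\begin{equation}\label{N}
\cN(V,\varphi):=\varphi_\sigma Y+\cM V_\sigma=0,\qquad Y:=B^\alpha Z_\alpha V+GV,\qquad\cM:=tM-B^\alpha Z_\alpha\varphi .
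\end{equation}
A prime on $\cN$, $Y$ or $\cM$ denotes the linearization, with $V$ and $\varphi$ regarded as independent. For $|I|\ge1$ define
\begin{equation}\label{good}
\Vc^I=Z^IV-\frac{Z^I(\tau\beta u)}{\mu}V_\sigma,\qquad\cC^I=Z^I\big(\cN(V,\varphi)\big)-\cN'(Z^IV,Z^I\varphi).
\end{equation}

\begin{lemma}\label{goodeq}
If $\cN(V,\varphi)=0$ and $\mu>0$, then
\begin{equation}\label{Weq}
\mu B^\alpha Z_\alpha\Vc^I+\cM\p_\sigma\Vc^I+\mathcal G\Vc^I=-\cC^I,
\end{equation}
where $\mathcal G$ is the derivative of $\cN$ with respect to the undifferentiated $V$.
\end{lemma}

\begin{proof}
Let $f$ be any function. In $\cN'(fV_\sigma,f\varphi_\sigma)$ the two terms containing $Z_\alpha f$ cancel, and the rest is $f\p_\sigma\cN+f_\sigma\cN=0$. Take $f=\mu^{-1}Z^I(\tau\beta u)$. Then $Z^I\varphi-f\varphi_\sigma$ is constant, while $\cN$ involves only derivatives of $\varphi$. Therefore $\cN'(Z^IV,Z^I\varphi)=\cN'(\Vc^I,0)$, which is the left side of \eqref{Weq}.
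\end{proof}

\section{Bootstrap assumptions and pointwise estimates}\label{S3}

From now on $\Omega_t$ is a set of points $(\sigma,y)$. We first fix $t_0$ large and then take $\ve$ small. At any fixed time, $\tau\to0$ as $\ve\to0$. So by \eqref{conv} and Proposition \ref{lin}, the coordinate $\sigma$ is well defined near $t=t_0$, and
\begin{equation}\label{init}
|Z^{\le14}V(t_0)|\le K_0,\qquad\mu(t_0)\ge\tfrac34\qquad\text{on }\Omega_{t_0},
\end{equation}
with $K_0$ independent of $t_0$.

Consider a smooth solution of \eqref{phi}--\eqref{N} on $\{t_0\le t<t_1,\ (\sigma,y)\in\Omega_t\}$ which has these initial values and vanishes for $\sigma\ge2R$. We call it \emph{admissible} if it satisfies the bootstrap assumptions
\begin{equation}\label{boot}
\mu>0,\qquad\tau\le2/H_*,\qquad|Z^{\le8}V|\le2K_0 .
\end{equation}
These imply $\nu\les1$ and $\mu\les1$. Since $\mu>0$, an admissible solution defines a solution $U$ of \eqref{sys} on a tube $\cD$. All solutions in Sections \ref{S3}--\ref{S6} are admissible.

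Let $\cO$ denote any smooth function of $(h,\nu,\tau,y,V,ZV,Z\varphi)$. By \eqref{phi}, $Z\varphi$ is itself a smooth function of the other arguments. Let $\cE$ denote any finite sum of terms of the forms
\[
h\cO,\qquad\cO\,w,\qquad\cO\,Zw .
\]
Lemma \ref{struct} and Taylor's formula give the following identities, which do not use the equation:
\begin{equation}\label{exp}
\begin{aligned}
&Y=\cO,&&Y_1=Du+L_1(y)(w,Zw)+h\cO,\\
&\cM=-t\Pi+\cO,\qquad&&\cM_{11}=\nu\beta u-D\varphi+\nu L_2(y)w+h\cO .
\end{aligned}
\end{equation}
Here $L_1(y)$ and $L_2(y)$ are linear forms. Moreover, $B^0_{11}-1$, $B^a_{11}$ and $G_{11}$ are of the form $h\cO$.

\begin{lemma}\label{low}
One has $w_\sigma=h\cO$, and $Du$, $Y_1$, $\cM_{11}$ are of type $\cE$. Furthermore,
\begin{equation}\label{lowb}
|Z^{\le7}w|+|Z^{\le6}\cE|\les h .
\end{equation}
\end{lemma}

\begin{proof}
The last $m-1$ rows of \eqref{N} give $w_\sigma=h\cO$. Since $D\varphi=\nu\beta u+\tau\beta Du$, \eqref{exp} yields
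\[
Y_1=Du+\cE,\qquad \cM_{11}=-\tau\beta Du+\cE .
\]
The first row of \eqref{N} is therefore $(\mu-\tau\beta u_\sigma)Du=\cE$. The coefficient on the left equals $1$, so $Du$, $Y_1$ and $\cM_{11}$ are of type $\cE$. By \eqref{boot}, $|Z^{\le7}w_\sigma|\les h$. Integration from $\sigma=2R$ gives the bound for $w$, and the bound for $\cE$ follows.
\end{proof}

\begin{lemma}\label{prod}
If $|I|+|J|\le14$ and $|I|,|J|\le j-1$, then
\[
|Z^I\cO|\,|Z^J\cO|\les1+|Z^{\le j}V|,\qquad|Z^I\cO|\,|Z^J\cE|\les|Z^{\le j}w|+h\big(1+|Z^{\le j}V|\big).
\]
For $1\le|I|\le14$, the difference between $Z^I\cO$ and the linearization of $\cO$ applied to $(Z^IV,Z^I\varphi)$ is $O(1+|Z^{\le14}V|)$.
\end{lemma}

\begin{proof}
By the chain rule, each term is a bounded function times factors $Z^{J_i}V$ or $Z^{J_i}ZV$, with $\sum|J_i|\le14$. At most one factor has $|J_i|\ge8$, and the others are bounded by \eqref{boot}. This proves the first estimate.

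In the second, every term contains $h$ or a distinguished factor coming from $w$. If some other factor has $|J_i|\ge8$, then the distinguished one has order at most $7$, and it is $O(h)$ by \eqref{lowb}. Otherwise the term is bounded by the distinguished factor.

In the last statement, the linearization removes exactly the terms with $J_i=I$.
\end{proof}

\begin{lemma}\label{bdry}
The matrix $\cM-\mu B^\alpha Z_\alpha\sigma_-$ is negative semidefinite.
\end{lemma}

\begin{proof}
Let $\tilde r=\be$ where $\mu\ge\frac12$, and $\tilde r=V_\sigma/u_\sigma$ where $\mu<\frac12$. In the second case $|u_\sigma|\gtrsim1$ by \eqref{phi}, and $\cM\tilde r=-\mu Y/u_\sigma$ by \eqref{N}. In both cases Lemma \ref{low} gives
\[
\tilde r=\be+O(h),\qquad|\cM\tilde r|\les\mu,\qquad|\tilde r\cdot\cM\tilde r|\les h\mu,\qquad|\tilde r\cdot B^a\tilde r|\les h .
\]
Write $z\in\R^m$ as $z_1\tilde r+z'$ with $z'\in\be^\perp$. For large $t$,
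\[
(\cM-\mu B^aZ_a\sigma_-)z\cdot z\le C\mu\big(hz_1^2+|z_1||z'|\big)-\tfrac t2|z'|^2\le Ch\mu|z|^2 .
\]
On the other hand, $\mu(D\sigma_-)B^0z\cdot z\ge c\,t^{-1/2}\mu|z|^2$. The claim follows for large $t_0$.
\end{proof}

The rear boundary of $\cD$ is $s=s_-(t,y):=\varphi(t,\sigma_-,y)$. The matrix in Lemma \ref{bdry} equals $tM-B^\alpha Z_\alpha s_-$ there, which is a negative multiple of $P^T(\sum_j\mathbf n_jA^j)P$. Hence Definition \ref{def}(i) holds. In particular, an admissible solution agrees with the solution of \eqref{sys} while the latter exists.

\section{Analysis of $\mu$ and formation of the shock}\label{S4}

Let $\mm(t)=\min_{\Omega_t}\mu$. By \eqref{phi} and \eqref{boot}, $0\le1-\mm\les\tau$.

\begin{proposition}\label{mu}
For fixed $t'\ge t_0$, and uniformly in $t\ge t'$ as $\ve\to0$,
\begin{equation}\label{mu1}
\mm(t)=1-\tau\big(H_*+O(t'^{-1/2})+o(1)\big).
\end{equation}
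The function $\mm$ is locally Lipschitz, and almost everywhere
\begin{equation}\label{mu2}
D\mm=-\frac\nu\tau(1-\mm)+O(t^{-1/2}).
\end{equation}
If $\mm(\bar t)=\frac12$, then for $t\ge\bar t$
\begin{equation}\label{mu3}
t^{-1/2}=o(\nu^2),\qquad-D\mm\sim\nu .
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{low}, $|Du_\sigma|\les h$, so $u_\sigma(t)=u_\sigma(t')+O(1/t')$. By \eqref{conv} and Proposition \ref{lin}, $u_\sigma(t')=\p_su_\infty+O(1/t')+o(1)$ on $\Omega_\infty$. Every point of $\Omega_t$ is within $Ct^{-1/2}$ of $\Omega_\infty$. This proves \eqref{mu1}.

Next,
\begin{equation}\label{Dmu}
D\mu=\nu\beta u_\sigma+O(h)=-\frac\nu\tau(1-\mu)+O(h).
\end{equation}
Since $\mu=1$ for $\sigma\ge2R$, $\mm(t)$ is the minimum of $\mu(t,\sigma-t^{-1/2},y)$ over the fixed set $\Omega_\infty$. It is therefore locally Lipschitz, and its derivative, where it exists, can be computed at a minimizer. Together with $|\mu_\sigma|\les1$, this gives \eqref{mu2}.

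For $t\ge\bar t$ we have $\tau\sim1$. If $d=2$, then $\nu\sim1$ and $t^{-1/2}\les\ve$. If $d=3$, then $\nu=\ve$ and $t\ge e^{c/\ve}$. This proves the first part of \eqref{mu3}. By \eqref{mu2}, $-D\mm\sim\nu$ whenever $t\ge\bar t$ and $\mm\le\frac34$. Hence $\mm$ stays at or below $\frac12$, and the second part follows.
\end{proof}

\begin{corollary}\label{shock}
Suppose that for each small $\ve$ there is an admissible solution on $[t_0,T^*_\ve)$ with $\inf\mu=0$. Then a shock forms at $T^*_\ve$, and \eqref{limit} holds.
\end{corollary}

\begin{proof}
By \eqref{mu3}, $\mm\to0$ as $t\to T^*_\ve$, and $\mm\sim h\nu\,(T^*_\ve-t)$ near that time. Since $1-\mm\les\tau$, we have $T^*_\ve\to\infty$. In \eqref{mu1}, let $t\to T^*_\ve$, then $\ve\to0$, and finally $t'\to\infty$. This gives \eqref{limit}.

By \eqref{boot} and the chain rule, $|U|\les h\nu$ and $|\nabla U|\les h\nu/\mu$. Also $\p_1U=h\nu PV_\sigma/\mu$, and $|u_\sigma|\gtrsim1$ where $\mu\le\frac12$. Hence
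\[
\|\nabla U(t)\|_{L^\infty(\cD_t)}\sim h\nu/\mm\sim(T^*_\ve-t)^{-1}.
\]
Property (iii) follows from \eqref{boot} and $\det\frac{\p x}{\p(\sigma,y)}=t^{d-1}\mu$.
\end{proof}

At a zero of $\mu$, equation \eqref{N} gives $\cM V_\sigma=0$ with $V_\sigma\neq0$. So the collapsing surfaces $\sigma=\text{const}$ are exactly characteristic at the singular points.

\section{Energy estimates for the good unknown}\label{S5}

All sums over $I$ below run over $1\le|I|\le14$. Set
\[
X=1+\sum_I|\Vc^I|,\qquad X_\perp=\sum_I|\Pi\Vc^I|,\qquad
E(t)=1+\sum_I\int_{\Omega_t}e^\sigma\mu\,B^0\Vc^I\cdot\Vc^I\,d\sigma dy .
\]
Then
\begin{equation}\label{XE}
\int_{\Omega_t}\mu X^2\les E,\qquad\int_{\Omega_t}X^2\les\mm^{-1}E,\qquad E(t_0)\les1 .
\end{equation}

\begin{lemma}\label{control}
One has
\[
1+|Z^{\le14}u|\les\mu X,\qquad|Z^{\le14}w|\les X_\perp+hX,\qquad1+|Z^{\le14}V|\les X.
\]
\end{lemma}

\begin{proof}
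For $Z^I=\p_\sigma$ the good unknown is $V_\sigma/\mu$. Hence $\mu^{-1}=1-\tau\beta u_\sigma/\mu\les X$, and so $1+|u|\les\mu X$. For general $I$, \eqref{phi} and \eqref{good} give
\[
\mu\,\be\cdot\Vc^I=Z^Iu-u_\sigma[Z^I,\tau\beta]u .
\]
The commutator has order less than $|I|$ and bounded coefficients, so the first estimate follows by induction. It implies $|\mu^{-1}Z^I(\tau\beta u)|\les X$. Since $|w|+|w_\sigma|\les h$, the second estimate follows from \eqref{good}. The third is a consequence of the first two.
\end{proof}

\begin{proposition}\label{energy}
There is $c>0$ such that
\begin{equation}\label{en}
DE+ct\int_{\Omega_t}X_\perp^2\le\Big(\frac\nu\tau(1-\mm)+Ch\Big)\frac E{\mm}+C\sum_I\int_{\Omega_t}|\cC^I\cdot\Vc^I| .
\end{equation}
\end{proposition}

\begin{proof}
Write $\Vc=\Vc^I$. Multiplying \eqref{Weq} by $2e^\sigma\Vc$ gives
\begin{equation}\label{id}
Z_\alpha(e^\sigma\mu B^\alpha\Vc\cdot\Vc)+\p_\sigma(e^\sigma\cM\Vc\cdot\Vc)=e^\sigma\big(Q\Vc\cdot\Vc-2\cC^I\cdot\Vc\big),
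\end{equation}
where $Q=Z_\alpha(\mu B^\alpha)+\p_\sigma\cM+\cM-2\mathcal G$.

The coefficients depend on $V$ through $h\nu V$. Therefore
\[
\mathcal Gz=\mu Gz+\nu\,(dM\cdot z)V_\sigma+O(h)|z| .
\]
By Lemmas \ref{struct} and \ref{low}, $\mathcal G=O(1)$, $\mathcal G_{11}=\nu\beta u_\sigma+O(h)$, and $|\cM_{11}|+|\p_\sigma\cM_{11}|\les h$. With \eqref{exp} and \eqref{Dmu}, we find
\[
Q=-t\Pi+O(1),\qquad Q_{11}=D\mu-2\nu\beta u_\sigma+O(h)=\frac\nu\tau(1-\mu)+O(h).
\]
We also have $(\be\cdot\Vc)^2=B^0\Vc\cdot\Vc+O(|\Vc||\Pi\Vc|+h|\Vc|^2)$ and $\frac\nu\tau|1-\mu|\les1$. Cauchy's inequality now yields
\[
Q\Vc\cdot\Vc\le-\frac t2|\Pi\Vc|^2+\frac\nu\tau(1-\mu)B^0\Vc\cdot\Vc+Ch|\Vc|^2 .
\]
Integrate \eqref{id} over $\Omega_t$. The front boundary contributes nothing. The rear boundary adds
\[
\int e^\sigma(\cM-\mu B^\alpha Z_\alpha\sigma_-)\Vc\cdot\Vc\,\big|_{\sigma=\sigma_-}dy
\]
to $DE$, and this is nonpositive by Lemma \ref{bdry}. Finally use $1-\mu\le\mu(1-\mm)/\mm$ and \eqref{XE}, and sum over $I$.
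\end{proof}

\section{Error terms and proof of Theorem \ref{T1}}\label{S6}

\subsection{The commutators $\cC^I$}

\begin{lemma}\label{err}
For $1\le|I|\le14$,
\[
|\cC^I|\les X,\qquad|\be\cdot\cC^I|\les X_\perp+hX+\nu\mu X .
\]
\end{lemma}

\begin{proof}
By the Leibniz rule, $\cC^I=\cC_1+\cC_2+\cC_3$, where
\begin{align*}
\cC_1&=\sum_{0<J<I}\binom IJ\big(Z^J\mu\,Z^{I-J}Y+Z^J\cM\,Z^{I-J}V_\sigma\big),\\
\cC_2&=\mu\big(Z^IY-Y'(Z^IV)\big),\\
\cC_3&=\big(Z^I\cM-\cM'(Z^IV,Z^I\varphi)\big)V_\sigma .
\end{align*}
We estimate them by Lemmas \ref{prod} and \ref{control}.

In $\cC_1$, each factor carries at most $13$ of the derivatives in $Z^I$. The large part $-t\Pi$ of $\cM$ meets only derivatives of $w_\sigma=h\cO$, so $|\cC_1|\les X$. In the first component, every product contains a derivative of $Y_1$, $\cM_{11}$ or $w_\sigma$. These are of type $\cE$ by Lemma \ref{low}, so $|\be\cdot\cC_1|\les X_\perp+hX$.

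Next, $|\cC_2|\les X$ because $Y=\cO$. In the expansion \eqref{exp} of $Y_1$, the term $Du$ makes no contribution to $\cC_2$. The other two terms contribute $O(|Z^{\le14}w|+hX)=O(X_\perp+hX)$.

In $\cC_3$, the part $-t\Pi$ gives $-(Z^It)\Pi V_\sigma$, which is bounded and has zero first component. The rest of the matrix in parentheses is $O(X)$, and it contributes $O(hX)$ when applied to $\Pi V_\sigma$. By \eqref{exp}, its $(1,1)$ entry is
\[
[Z^I,\nu\beta]u+O\big(|Z^{\le14}w|+hX\big).
\]
Finally, $|[Z^I,\nu\beta]u|\les\nu|Z^{\le13}u|\les\nu\mu X$.
\end{proof}

\subsection{Improvement of the bootstrap assumptions}

By Lemma \ref{err},
\[
|\cC^I\cdot\Vc^I|\les XX_\perp+hX^2+\nu\mu X^2.
\]
The first term is absorbed by the left side of \eqref{en}, at the cost of $ChX^2$. With \eqref{XE}, this gives
\begin{equation}\label{final}
DE\le\Big(\frac\nu\tau(1-\mm)+Ch\Big)\frac E{\mm}+C\nu E .
\end{equation}
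Note that $\int(\nu+h)\,dt/t\les1$. As long as $\mm\ge\frac12$, \eqref{final} implies $DE\les(\nu+h)E$, and so $E\les1$. After the time $\bar t$ of Proposition \ref{mu}, \eqref{mu2} and \eqref{mu3} bound the factor in parentheses by $-2D\mm$. Then $D(\mm^2E)\les\nu\mm^2E$. Hence at all times
\begin{equation}\label{top}
E\les\mm^{-2},\qquad\|Z^{\le14}V\|_{L^2(\Omega_t)}\les\mm^{-3/2}.
\end{equation}

Since the sets $\Omega_t$ decrease, for $t\ge\bar t$ and any $f$ we have
\[
\|f\|_{L^2(\Omega_t)}\le\|f\|_{L^2(\Omega_{\bar t})}+\int_{\bar t}^t\|Df\|_{L^2(\Omega_{t'})}\frac{dt'}{t'} .
\]
By \eqref{mu3}, $dt'/t'\les\bar\nu^{-1}|d\mm|$, where $\bar\nu=\nu(\bar t)$. Applying this twice to \eqref{top}, we obtain
\[
\|Z^{\le13}V\|_{L^2(\Omega_t)}\les\bar\nu^{-1}\mm^{-1/2},\qquad\|Z^{\le12}V\|_{L^2(\Omega_t)}\les\bar\nu^{-2}\les t^{1/2}.
\]
The last inequality uses \eqref{mu3} again. The bound by $t^{1/2}$ also holds while $\mm\ge\frac12$, by \eqref{top}. As $d\le3$, Sobolev's inequality gives $|Z^{\le10}V|\les t^{1/2}$.

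The factor $h$ in Lemma \ref{low} compensates for this growth. Indeed, Lemmas \ref{low} and \ref{prod} give successively
\[
|Z^{\le9}w_\sigma|\les t^{-1/2},\qquad|Z^{\le9}w|\les t^{-1/2},\qquad|Z^{\le8}Du|\les t^{-1/2}.
\]
Thus $|Z^{\le8}DV|\les t^{-1/2}$. Integrating from $t_0$, and using \eqref{init} and \eqref{mu1}, we conclude for large $t_0$ and small $\ve$ that
\begin{equation}\label{imp}
|Z^{\le8}V|\le K_0+Ct_0^{-1/2}\le\tfrac32K_0,\qquad\tau\le\frac3{2H_*}.
\end{equation}

\subsection{Continuation up to the shock}

By \eqref{init}, an admissible solution exists for a short time. Take a maximal one, defined for $t_0\le t<T^*_\ve$. This time is finite by \eqref{boot}. Suppose that $\inf\mu>0$.

Then $U$ is bounded in $C^1(\cD)$, and the sections $\cD_t$ are uniformly bi-Lipschitz images of $\Omega_\infty$. In the usual $H^k(\cD_t)$ energy estimates for \eqref{sys}, the boundary terms have a favorable sign by Lemma \ref{bdry}. Moser's inequalities therefore bound all Sobolev norms, and $U$ is smooth up to $t=T^*_\ve$.

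Extend $U(T^*_\ve)$ from its section to a smooth compactly supported function with small supremum norm, which vanishes for $s\ge2R$ near that section. Solve \eqref{sys} with these data for a short time. The surface $s=2R$ is a fastest characteristic surface of the zero state, so near the tube the solution still vanishes ahead of it. On the section we have $\p_s(s-\tau\beta u)=1/\mu>0$. Hence $\sigma$ remains a coordinate on a neighborhood, and the solution of \eqref{phi}--\eqref{N} continues smoothly past $T^*_\ve$. By \eqref{imp}, it stays admissible for a short time, contrary to maximality.

Therefore $\inf\mu=0$, and Corollary \ref{shock} gives the shock and \eqref{limit}. The last assertions of Theorem \ref{T1} follow from $T_\ve\le T^*_\ve$ and $H_0\le H_*\le H$, by letting $H_0$ approach or equal $H$. \qed

\section{Proof of Theorem \ref{T2}}\label{S7}

Each problem will be written in the form \eqref{sys}, with $\lambda_0>0$. Its constraints, namely $\dv\bB=0$ or the vanishing of the curl of the gradient variables, also hold on $\cD$. Indeed, they are propagated along curves of speed $O(\ve)$. Along such a curve $s$ decreases at a rate $\gtrsim1$, while $s_-$ changes at a rate $O(h)$. Followed backward, the curve therefore reaches the undisturbed region or $t=t_0$ without crossing the rear boundary.

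\subsection{Shocks generated at second order}

Some profiles emit no fast wave at the linear level. The slow waves then generate one through the quadratic terms, as in Lighthill's theory of aerodynamic sound \cite{Li}. On bounded time intervals, $U=\ve U^{(1)}+\ve^2U^{(2)}+O(\ve^3)$ in $C^\infty$, where
\[
\p_tU^{(2)}+A^0(0)^{-1}\sum_jA^j(0)\p_jU^{(2)}=N,\qquad U^{(2)}|_{t=0}=0,
\]
and $N$ is quadratic in $U^{(1)}$ and its first derivatives.

\begin{lemma}\label{second}
Let $\xi_0$ be regular. Suppose that $U^{(1)}=0$ for $x\cdot\xi_0\ge R+c't$, where $c'<\lambda_0(\xi_0)$. Define
\[
\Phi(s)=\int_0^\infty\cR[\ell(\xi_0)\cdot N(t)]\big(s+\lambda_0(\xi_0)t,\xi_0\big)\,dt .
\]
If $-\Gamma(\xi_0)\p_s(-\p_s)^n\Phi(s_*)>0$ for some $s_*$, then a shock of order $2$ forms. This applies in particular when $\Gamma(\xi_0)\ne0$ and $\Phi\not\equiv0$ has compact support.
\end{lemma}

\begin{proof}
Take $\xi_0=e_1$ and $\lambda=\lambda_0(e_1)$. For each $s$, the integral defining $\Phi$ runs over a bounded interval. Choose $t_*$ so large that
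\[
s_0:=s_*+\lambda t_*\ge R_*+5,\qquad\text{where }R_*:=R+c't_* .
\]
Let $\chi(x_1)$ be smooth, equal to $0$ for $x_1\le R_*$ and to $1$ for $x_1\ge R_*+1$. Then $\ve^{-2}\chi U(t_*)\to\chi U^{(2)}(t_*)$ in $C^\infty$. The supports lie in a fixed ball $\mathcal B$ centered at $0$, which we take to contain the whole disturbed region at time $t_*$. By Duhamel's formula,
\[
\cR[\ell\cdot\chi U^{(2)}(t_*)](s,e_1)=\Phi(s-\lambda t_*)\qquad\text{for }s\ge R_*+1 .
\]
Hence \eqref{point} holds at $(s_0,e_1)$ for this profile. We apply Sections \ref{S2}--\ref{S6} to the data $\chi U(t_*)$, with $\ve^2$ in place of $\ve$ and with time measured from $t_*$. This gives a tube in which a shock forms.

It remains to check that the original and the truncated solutions agree on the initial section of the tube. For small $\ve$, each point of this section satisfies $x\cdot\zeta\ge\lambda_0(\zeta)t_0+s_0-2$ with $\zeta=\zeta(y)$. The speeds of the solutions differ from those at $0$ by $O(\ve)$. So the value at that point depends only on the data in $\{x\cdot\zeta\ge s_0-3\}$. If $K$ is large, then $\zeta$ is so close to $e_1$ that this half-space meets $\mathcal B$ only where $x_1\ge s_0-4\ge R_*+1$. The two sets of data agree there.

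The final assertion follows as in the passage from \eqref{nonzero} to \eqref{point}.
\end{proof}

\subsection{Elastic waves}

Adding a multiple of the null Lagrangian $(\tr\mathsf p)^2-\tr\mathsf p^2$ does not change \eqref{el}. So we may assume that the quadratic part of $W$ is $\frac12c_2^2|\mathsf p|^2+\frac12(c_1^2-c_2^2)(\tr\mathsf p)^2$, which is positive definite. Then $U=(v,\mathsf p)=(\p_t\phi,\nabla\phi)$ solves the symmetric hyperbolic system
\[
\p_tv=\dv W'(\mathsf p),\qquad W''(\mathsf p)(\p_t\mathsf p-\nabla v)=0 .
\]
Here $\lambda(U,\xi)^2$ is the largest eigenvalue of the form $e\mapsto W''(\mathsf p)(e\otimes\xi,e\otimes\xi)$. Thus $\lambda_0=c_1|\xi|$, every direction is regular, and
\[
\kappa=c_1^2,\quad r=(-c_1\xi,\xi\otimes\xi),\quad\Gamma=\frac{k_1}{2c_1},\quad
\cR[\ell\cdot U_0]=\frac12\Big(\p_s\cR[\xi\cdot f_0]-\frac1{c_1}\cR[\xi\cdot f_1]\Big).
\]
This gives the formula for $H$ in \eqref{elH}, and the maximum is attained. The two terms in $\cR[\ell\cdot U_0]$ have opposite parity under $(s,\xi)\mapsto(-s,-\xi)$. Since $\p_s\cR[\xi\cdot f]=\cR[\dv f]$, condition \eqref{nonzero} holds unless $\dv f_0=\dv f_1=0$. Theorem \ref{T1} and \eqref{lb} prove \eqref{elH}.

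Now let the data be nonzero and divergence free. The linear displacement $\phi^{(1)}$ is then divergence free and solves the wave equation with speed $c_2$. Lemma \ref{second} applies in every direction $\xi$, with $\Phi=-\psi'/(4c_1)$, where
\[
\psi(s)=\int_0^\infty\cR\big[W'''(0)(\xi\otimes\xi,\nabla\phi^{(1)}(t),\nabla\phi^{(1)}(t))\big](s+c_1t,\xi)\,dt .
\]
It suffices to find $\xi$ for which $\psi'''$ takes both signs.

Only times $t\les1+|s|$ contribute to $\psi$ on $[s,\infty)$. Conservation of the linear energy therefore gives $\int_s^\infty|\psi|\les1+|s|$. Also $\psi=0$ for $s\ge R$. If $\psi'''$ had one sign and $\psi\not\equiv0$, then $|\psi|$ would grow at least quadratically as $s\to-\infty$, which is impossible. So we need only show that $\psi\not\equiv0$ for some $\xi$.

For this we compute the mean value of $\psi$ at $-\infty$, which resembles the nonlinear memory of \cite{Ch91}. By Kirchhoff's formula, $\phi^{(1)}$ is supported in $\big||x|-c_2t\big|\le R$, and
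\[
\nabla\phi^{(1)}=|x|^{-1}\Psi(|x|-c_2t,\omega)\otimes\omega+O(t^{-2}),\qquad\omega=x/|x| .
\]
Here $\Psi\not\equiv0$ because the data are nonzero, and $\Psi\cdot\omega=0$ because $\dv\phi^{(1)}=0$. Consequently, as $\delta\to0+$,
\begin{align*}
\delta\int e^{\delta s}\psi\,ds&=\delta\int_0^\infty\!\!\int e^{\delta(x\cdot\xi-c_1t)}W'''(0)(\xi\otimes\xi,\nabla\phi^{(1)},\nabla\phi^{(1)})\,dxdt\\
&\longrightarrow\int_\R\int_{\mathbb S^2}\frac{W'''(0)(\xi\otimes\xi,\Psi\otimes\omega,\Psi\otimes\omega)}{c_1-c_2\,\omega\cdot\xi}\,d\omega ds .
\end{align*}
By isotropy, the integral of this limit over $\xi\in\mathbb S^2$ is $k_2\iint|\Psi|^2\ne0$. This proves (A).

\subsection{The full Euler system}

For $U=(p-\bar p,v,S-\bar S)$ the system is symmetric hyperbolic, with $\lambda=v\cdot\xi+c|\xi|$. Every direction is regular. At the background state,
\[
r=(c,\xi,0),\qquad\ell\cdot U_0=\tfrac12(p_1/c+\xi\cdot v_1),\qquad\Gamma=\frac{2p_\rho+p_{\rho\rho}}{2c^2}>0 .
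\]
By parity, \eqref{nonzero} holds unless $p_1=\dv v_1=0$. The supremum $H$ is attained, since $\p_sF\to0$ uniformly as $|s|\to\infty$. Thus Theorem \ref{T1} gives the first case of (B).

If $p_1=\dv v_1=0$, then $U^{(1)}=U_0$ is stationary. The pressure component of $N$ vanishes, and its velocity component is $-\dv(v_1\otimes v_1)$. Hence
\[
\Phi(s)=\frac1{2c}\cR[(\xi_0\cdot v_1)^2](s,\xi_0).
\]
This has compact support, and it is nonzero for some $\xi_0$ if $v_1\not\equiv0$. Lemma \ref{second} completes the proof of (B).

\subsection{Magnetohydrodynamics}

System \eqref{mhd} is symmetric hyperbolic as written. Put $c_f^2=c^2+|\bb|^2$. The fastest speed is given by
\begin{equation}\label{fast}
2\lambda_0^2=c_f^2|\zeta|^2+\sqrt{\Delta(\zeta)},\qquad\Delta(\zeta)=|\zeta|^2\big(c_f^4|\zeta|^2-4c^2(\bb\cdot\zeta)^2\big).
\end{equation}
Let $\xi\perp\bb$ be a unit vector. The speeds in this direction are $0$ and the simple speeds $\pm c_f$. Near $\xi$,
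\[
\lambda_0^2=c_f^2|\zeta|^2-c^2c_f^{-2}(\bb\cdot\zeta)^2+O\big((\bb\cdot\zeta)^4\big).
\]
The quadratic form on the right is positive definite, so $\xi$ is regular. Moreover,
\[
r=\Big(\frac{c^2}{c_f},\xi,\frac\bb{c_f},0\Big),\qquad
\ell\cdot U_0=\frac12\Big(\frac{p_1+\bb\cdot\bB_1}{c_f}+\xi\cdot v_1\Big),\qquad
\Gamma=\frac{2p_\rho+p_{\rho\rho}+3|\bb|^2}{2c_f^2}>0 .
\]
By continuity, all directions in a symmetric band around this equator are regular, with $\Gamma\neq0$.

Suppose that \eqref{nonzero} fails. Then $\ell(\xi)\cdot\hat U_0(z\xi)=0$ for all real $z$ and all $\xi$ in the band. Use the relation $\lambda^4=c_f^2|\zeta|^2\lambda^2-c^2|\zeta|^2(\bb\cdot\zeta)^2$. One checks directly that the left eigenvector for $\lambda=\pm\lambda_0(\zeta)$ is a nonzero multiple of the form
\[
\lambda^3\,\zeta\cdot v+\lambda^2|\zeta|^2(p+\bb\cdot\bB)-\lambda|\zeta|^2(\bb\cdot\zeta)\,\bb\cdot v-|\zeta|^2(\bb\cdot\zeta)^2p-\lambda^2(\bb\cdot\zeta)\,\zeta\cdot\bB .
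\]
Taking $\xi=\pm\zeta/|\zeta|$, we see that this form annihilates $\hat U_0(\zeta)$ for both signs of $\lambda$. Since $\zeta\cdot\hat\bB_1=0$, its odd and even parts give, on an open set of $\zeta$,
\[
\lambda_0^2\,\zeta\cdot\hat v_1=|\zeta|^2(\bb\cdot\zeta)\,\bb\cdot\hat v_1,\qquad
\lambda_0^2(\hat p_1+\bb\cdot\hat\bB_1)=(\bb\cdot\zeta)^2\hat p_1 .
\]
The Fourier transforms are entire. If either coefficient of $\lambda_0^2$ were not identically zero, \eqref{fast} would make the polynomial $\Delta$ the square of a meromorphic function on $\mathbb C^3$. But $\Delta$ has a simple zero wherever $\zeta\cdot\zeta=0$ and $\bb\cdot\zeta\ne0$. Hence both coefficients vanish, and
\begin{equation}\label{alf}
p_1=\dv v_1=\bb\cdot v_1=\bb\cdot\bB_1=0 .
\end{equation}
In all other cases Theorem \ref{T1} gives a shock of order $1$.

Assume \eqref{alf} and $(v_1,\bB_1)\not\equiv0$. The linear solution has zero pressure and stationary entropy, and
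\[
(v^{(1)}\pm\bB^{(1)})(t,x)=(v_1\pm\bB_1)(x\pm t\bb).
\]
So Lemma \ref{second} applies to $\xi\perp\bb$ with $c'=0$. The pressure component of $N$ vanishes, and its magnetic component is orthogonal to $\bb$. Let $\rho_1=-p_SS_1/c^2$ be the linear density perturbation. Then
\[
2\cR[\ell\cdot N]=-\p_t\cR[\rho_1\,\xi\cdot v^{(1)}]-\p_s\cR[e],\qquad
e=(\xi\cdot v^{(1)})^2-(\xi\cdot\bB^{(1)})^2+\tfrac12|\bB^{(1)}|^2 .
\]
After a finite time, the two Alfv\'en packets have separated from each other and from the support of $\rho_1$. From then on $\rho_1v^{(1)}=0$ and $e=\frac12|\bB^{(1)}|^2$. Also $\cR[e]$ is then independent of $t$, and
\[
\int e\,dx=\bar e:=\frac14\int\big(|v_1|^2+|\bB_1|^2\big)dx>0 .
\]
Consequently, $\int_0^\infty\cR[e(t)](s+c_ft,\xi)\,dt$ equals $\bar e/c_f$ for $s\ll0$ and vanishes for $s\ge R$. It follows that $\Phi$ has compact support and
\[
2\int\Phi\,ds=\int\rho_1\,\xi\cdot v_1\,dx+\frac{\bar e}{c_f}.
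\]
The right side is positive for at least one of $\pm\xi$. Lemma \ref{second} completes the proof of (C).

\subsection{Quasilinear wave equations in 2D}

With $U=(\phi_0,\phi_1,\phi_2)=(\p_t\phi,\nabla\phi)$ and summation over $j,k=1,2$, equation \eqref{wave} becomes
\[
\p_t\phi_0-2g^{0j}\p_j\phi_0-g^{jk}\p_j\phi_k=0,\qquad g^{jk}(\p_t\phi_k-\p_k\phi_0)=0 .
\]
This system is symmetric hyperbolic, with $\lambda_0=|\xi|$, and every direction is regular. With $\hat\xi=(-1,\xi)$,
\[
r=\hat\xi,\qquad\Gamma(\xi)=\frac12\sum_{i,j,k=0}^2\frac{\p g^{ij}}{\p\phi_k}(0)\,\hat\xi_i\hat\xi_j\hat\xi_k,\qquad
\cR[\ell\cdot U_0]=\tfrac12\big(\p_s\cR[f_0]-\cR[f_1]\big).
\]
The first null condition is the identity $\Gamma\equiv0$. When it fails, the trigonometric polynomial $\Gamma$ has finitely many zeros. By parity, $\cR[\ell\cdot U_0]\not\equiv0$ for nonzero data, and by continuity this function is nonzero for an open set of directions. Hence \eqref{nonzero} holds, and $H$ is attained as in (B). Theorem \ref{T1} and \eqref{lb} give (D). \qed

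\end{document}
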